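# Continuity of the gradient for the Monge–Ampère equation with no convexity and no sign condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** A function of class $W^{2,n}$ in $n$ variables can have an unbounded gradient. We prove that it is of class $C^1$ as soon as the positive part, or the negative part, of its Hessian determinant belongs to $L^q$ for some $q>1$. We then extend the maximum principle of Hartman and Nirenberg to $W^{2,n}$ functions, and we show that $W^{2,n}$ isometric immersions of a Riemannian $n$-manifold in $\mathbb R^{2n-1}$ are of class $C^1$. The main tool is an inequality of Alexandrov type which bounds difference quotients rather than the supremum.

**Keywords:** Monge–Ampère equation, gradient maps, critical Sobolev exponent, isometric immersions.

**MSC (2020):** 35J96, 35B65, 26B10, 53C42.

**Contents**

1. Introduction and main results
2. The setting and the statements
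3. A small gradient range forces a Lipschitz bound
4. Continuity of the gradient at the critical exponent
5. Contact sets when the gradient range is negligible
6. Failure of continuity under weaker assumptions
7. Auxiliary lemmas
8. A remark on isometric immersions

## 1. Introduction and main results

The subject of this paper is the equation

$$\det D^2u=f\qquad\text{a.e. in }\Omega, \tag{1.1}$$

where $\Omega\subset\mathbb R^n$ is open, $n\ge2$ and $u\in W^{2,n}_{\rm loc}(\Omega)$. The solution need not be convex and $f$ may vanish or change sign, so the equation has no definite type.

If $u$ is smooth and $f$ does not change sign, a theorem of Hartman and Nirenberg [HN] gives

$$\partial\big(\nabla u(\overline D)\big)\subset\nabla u(\partial D)\qquad\text{for every open }D\Subset\Omega. \tag{1.2}$$

In particular $\nabla u$ obeys a maximum principle. This is special to gradients: a field $(\beta,0,\dots,0)$, with $\beta$ a bump function, has zero Jacobian and violates (1.2).

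The space $W^{2,n}$ is the natural one for making the determinant integrable, and it just fails to embed in $C^1$. Does (1.1) restore the continuity of the gradient? Does (1.2) survive?

Continuity is known in the following cases.

- If $f>0$ a.e., it follows from the theorem of Vodop'yanov and Gol'dshtein [VG], which does not use the gradient structure.
- If $n=2$, one can add to $\nabla u$ the field $M(-x_2,x_1)$. This raises the Jacobian by $M^2$ and reduces every $f$ bounded below to the previous case. For this device see Kirchheim [Ki] and Pakzad [Pa].
- If $f=0$, Jerrard and Pakzad [JP] proved continuity in every dimension, by showing first that $u$ is ruled.

For $n\ge3$ the first question has remained open, to our knowledge, even when $f$ is only assumed to be nonnegative, or bounded. We answer both questions affirmatively. The main points are the following.

**§3.** Let $|\nabla u|\le L$ on the boundary of a ball. Then $u$ is $L$-Lipschitz in the ball up to an additive error, controlled by the size of the part of the gradient range which lies outside $\overline B_L$. *Either one of the two parts $(\det D^2u)^\pm$ is enough to bound this error.*

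**§4.** A solution of (1.1) is of class $C^1$ if $f^+$ or $f^-$ belongs to $L^q_{\rm loc}$ for some $q>1$.

**§5.** If a $C^1$ function has negligible gradient range, each set where its graph touches a tangent hyperplane lies in the convex hull of its own boundary trace. This gives (1.2) in $W^{2,n}$ when $f$ does not change sign.

**§6.** The result of §4 fails for $q=1$, for Sobolev exponents below $n$, and for fields which are not gradients.

**§8.** Isometric immersions of class $W^{2,n}$ with codimension at most $n-1$ are of class $C^1$, *for every metric of class $C^{1,1}$*. The flat case is in [JP].

The proofs use the cohomology of sublevel sets of $u$ minus a linear function, and several ingredients come from elsewhere. The continuity of Čech groups of such sets is familiar from the theory of tight immersions [Ku]. Their stability under uniform perturbations is that of persistent homology [CEH]. The subadditivity used in §5 is that of torsion in Tamarkin's category [GS], and Lemma 7.2 is a version of the inversion of the Fourier–Sato transform [KS]. Critical groups were applied to Sobolev gradient maps by Guerra and Tione [GT], in their proof of Šverák's conjecture on the index of the Hessian.

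**1.1. Remark.** We always take the continuous representative of $u\in W^{2,n}_{\rm loc}$. It lies in $W^{1,p}_{\rm loc}$ for every finite $p$, so it is differentiable almost everywhere, with differential given by the weak gradient.

## 2. The setting and the statements

We write $B_r(x)$ for open balls, $B_r=B_r(0)$, $|E|$ for Lebesgue measure and $(\nabla u)_B$ for the mean of $\nabla u$ on $B$.

### Sobolev solutions

**2.1. Theorem.** *Let $u\in W^{2,n}_{\rm loc}(\Omega)$ and let $g$ be one of the two functions $(\det D^2u)^\pm$. Assume that $g\in L^q_{\rm loc}(\Omega)$, with $1<q<\infty$. Then $u\in C^1(\Omega)$. Moreover, if $B=B_{2R}(x)\Subset\Omega$,*

$$|\nabla u(x)-(\nabla u)_B|\le C(n,q)\Big(\|D^2u\|_{L^n(B)}+R^{1-1/q}\|g\|_{L^q(B)}^{1/n}\Big). \tag{2.1}$$

**2.2. Theorem.** *Let $u\in W^{2,n}_{\rm loc}(\Omega)$ satisfy $\det D^2u\ge0$ a.e., or $\det D^2u\le0$ a.e. Then for every open $D\Subset\Omega$*

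$$\deg(\nabla u,D,p)\neq0\qquad\text{for all }p\in\nabla u(D)\setminus\nabla u(\partial D),$$

*and (1.2) holds. If $\Omega$ is bounded and $\nabla u$ extends continuously to $\overline\Omega$, then $\nabla u(\Omega)\subset\operatorname{conv}\nabla u(\partial\Omega)$.*

For smooth $u$ the last inclusion follows from [HN]. For $u\in C^2(\Omega)\cap C^1(\overline\Omega)$ with nonnegative determinant, Ricceri proved it for $n=2$ in [R1] and conjectured it for all $n$ in [R2].

### Functions of class $C^1$

Both theorems rest on statements in which no second derivative appears.

**2.3. Theorem.** *Let $u\in C^1(\overline B_R)$, with $|\nabla u|\le L$ on $\partial B_R$. Let $\rho>0$ be such that $\nabla u(\overline B_R)\setminus\overline B_L$ contains no closed ball of radius $\rho$. Then*

$$|u(x)-u(y)|\le L|x-y|+210(n+2)R\rho\qquad\text{for all }x,y\in\overline B_R.$$

**2.4. Corollary.** *If $u\in C^2(\overline B_R)$ and $|\nabla u|\le L$ on $\partial B_R$, then for either choice of sign*

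$$|u(x)-u(y)|\le L|x-y|+C(n)R\Big(\int_{B_R}(\det D^2u)^\pm\Big)^{1/n}\qquad\text{for all }x,y\in\overline B_R.$$

For $L=0$, Theorem 2.3 is Alexandrov's maximum principle up to the value of the constant. For $L>0$ it is essential to us that the coefficient of $|x-y|$ is exactly $L$, since the inequality will be iterated over infinitely many scales.

**2.5. Definition.** The *contact set* of $u\in C^1(\Omega)$ at $x$ is

$$Z_x=\{z\in\Omega:\ \nabla u(z)=\nabla u(x),\ \ u(z)=u(x)+\nabla u(x)\cdot(z-x)\}.$$

**2.6. Theorem.** *Let $u\in C^1(\Omega)$ and $x\in D\Subset\Omega$, with $D$ open.*

1. *If $|\nabla u(\Omega)\cap U|=0$ for some neighborhood $U$ of $\nabla u(x)$, then $x\in\operatorname{conv}(Z_x\cap\partial D)$.*
2. *If $\mathcal H^{k+1}(\nabla u(\Omega))=0$, with $1\le k\le n-1$, then $x\in\operatorname{conv}(Z_x\cap\Pi\cap\partial D)$ for every $(k+1)$-plane $\Pi$ through $x$.*
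3. *In the situation of (2), suppose that near $x$ the set $Z_x$ meets each translate of some $k$-dimensional subspace at most once. Then $Z_x$ coincides near $x$ with an $(n-k)$-plane.*

In two variables, Pogorelov [Po] and Korobkov [Ko] showed that a $C^1$ function with negligible gradient range is ruled. Theorem 2.6 is only a partial extension of this: we do not prove that the additional assumption in (3) can be dispensed with when looking for rulings. Only (1) is needed for Theorem 2.2.

### Cohomology of sublevel sets

Let $N\subset\mathbb R^n$ be compact, and let $F,b,b'$ be continuous functions on $N$ with $b\le b'$. Using Čech cohomology with coefficients in $\Bbbk=\mathbb Z_2$, we set

$$H(F;b,b')=\check H^*\big(\{F\le b'\},\{F\le b\}\big),$$

where all sets are taken inside $N$. For $\eta\ge0$ the inclusion of pairs induces a *shift map*

$$\tau_\eta:H(F;b+\eta,b'+\eta)\to H(F;b,b').$$

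We use three properties. The first two are standard [Sp, Chapter 6], and the third follows from the inclusions between the sublevel sets.

**(H1)** For $b\le b'\le b''$ the sequence $H(F;b',b'')\to H(F;b,b'')\to H(F;b,b')$ is exact, and it commutes with the shift maps.

**(H2)** $H(F;b,b')$ is the direct limit of $H(F;b+\eta,b'+\eta)$ as $\eta\downarrow0$. It therefore vanishes if $\tau_\eta=0$ for all small $\eta>0$.

**(H3)** If $|F-\widetilde F|\le\delta$, the map $\tau_{\eta+2\delta}$ with target $H(F;b,b')$ factors through the map $\tau_\eta$ with target $H(\widetilde F;b+\delta,b'+\delta)$.

**2.7. Definition.** A *$C^1$ body* is a compact set $N=\{\psi\le0\}$, where $\psi\in C^1(\mathbb R^n)$ and $\nabla\psi\ne0$ on $\{\psi=0\}$. A $C^1$ function $F$ is *regular* at $z\in N$ if one of the following holds:

- $F(z)\neq0$;
- $z$ is interior to $N$ and $\nabla F(z)\ne0$;
- $z\in\partial N$ and $\nabla F(z)$, $\nabla\psi(z)$ are linearly independent.

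Three lemmas on these notions are proved in §7, independently of the other sections.

## 3. A small gradient range forces a Lipschitz bound

The idea is the following. Suppose that a chord of the graph is much steeper than $L$. Adding to $u$ a suitable convex function, with all its slopes outside $\overline B_L$, then produces a deep well. On the other hand, each of these slopes is close to one which produces no critical point at all. Lemma 7.2 shows that the two facts are incompatible.

**Proof of Theorem 2.3.** By scaling we take $R=1$. By symmetry and continuity it is enough to bound $u(y)-u(x)$ for distinct $x,y\in B_1$. Set

$$L_1=L+\rho,\qquad s=L+4\rho.$$

*1: Extension.* Choose $r_0<1$ such that $x,y\in B_{r_0}$ and $|\nabla u|\le L_1$ outside $B_{r_0}$. Take $r\in C^1([0,\infty))$ with $r(t)=t$ on $[0,r_0]$, $0\le r'\le1$, and $r$ constant on $[1,\infty)$. Define

$$v(z)=u\big(r(|z|)\,z/|z|\big).$$

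Then $v\in C^1(\mathbb R^n)$, $v=u$ on $B_{r_0}$, and $|\nabla v|\le L_1$ outside $B_{r_0}$. For $|z|\ge1$ the vector $\nabla v(z)$ is orthogonal to $z$ and has length at most $L_1/|z|$. By the assumption on $\rho$,

$$\text{every closed ball of radius }\rho\text{ disjoint from }\overline B_{L_1}\text{ contains a point outside }\nabla v(\mathbb R^n). \tag{3.1}$$

After adding a constant we have $|v|\le\pi L_1$ outside $B_1$. We claim that

$$|v|\le6s\quad\text{on }\mathbb R^n. \tag{3.2}$$

Indeed, suppose that $v>\pi L_1+2s$ somewhere. Then for every $|\xi|\le s$ the function $v(z)-\xi\cdot z$ attains its maximum over $\overline B_1$ at an interior point. Hence $\overline B_s\subset\nabla v(\mathbb R^n)$, against (3.1). The same argument applies to $-v$.

*2: The well.* Let $e=(y-x)/|y-x|$ and write

$$x=x_*+t_1e,\qquad y=x_*+t_2e,\qquad x_*\perp e.$$

Then $|x_*|<1$ and $-1<t_1<t_2<1$. A general point is written $z=x_*+te+w$, with $w\perp e$. Put $T=\sup|\nabla v|+16s$ and

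$$\Lambda=\{\lambda:\ |\lambda\cdot e-s|<\rho,\ \ |\lambda-(\lambda\cdot e)e|<T\},\qquad F_\lambda(z)=v(z)-\lambda\cdot(z-x_*).$$

The upper envelope of these functions is

$$\varphi(z)=\sup_{\lambda\in\Lambda}F_\lambda(z)=v(z)-st+\rho|t|+T|w|.$$

Let $\varphi_0(t)=\varphi(x_*+te)$ and $\Delta=\varphi_0(t_2)-\varphi_0(t_1)$. Since $|x-y|<2$,

$$\Delta\ge u(y)-u(x)-L|x-y|-9\rho. \tag{3.3}$$

From (3.2) and the choice of $T$ we get

$$|\varphi_0|\le8s\ \text{ on }[-1,1],\qquad\varphi_0\ge-7s\ \text{ on }(-\infty,1],\qquad\varphi_0(-14)\ge8s,$$

together with $\varphi(z)\ge\varphi_0(t)+16s|w|$. Hence $\varphi\ge\varphi_0(t_2)$ on the boundary of the cylinder

$$Q=\{-14<t<t_2,\ |w|<1\},$$

which contains $x$. If $m=\min_{\overline Q}\varphi$, we thus have

$$|m|\le8s,\qquad\Delta\le16s,\qquad\varphi\ge m+\Delta\ \text{ on }\partial Q. \tag{3.4}$$

From now on we work in $N=\overline B_{100}\supset\overline Q$. Set $\eta=202\rho$ and assume, by contradiction, that

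$$\Delta\ge(n+2)\eta. \tag{3.5}$$

Take $b=m-(n+2)\eta$ and $b'=m$. The set $\{\varphi\le b'+(n+1)\eta\}$ does not meet $\partial Q$, and the set $\{\varphi\le b+(n+1)\eta\}$ does not meet $\overline Q$. The indicator function of $Q$ therefore defines a class of degree zero of this pair. Its restriction to $\{\varphi\le b'\}$ is not zero, because the value $m$ is attained in $Q$. Thus

$$\tau_{(n+1)\eta}:H\big(\varphi;b+(n+1)\eta,b'+(n+1)\eta\big)\to H(\varphi;b,b')\quad\text{is not zero.} \tag{3.6}$$

*3: Linear perturbations.* Let $\lambda\in\Lambda$. Since $\lambda\cdot e>L_1+2\rho$, by (3.1) there is $\xi\notin\nabla v(\mathbb R^n)$ with $|\xi-\lambda|\le\rho$. It satisfies $|\xi|\ge s-2\rho\ge\max\{L_1,s/2\}$, and $F_\xi$ has no critical points.

Suppose that $\nabla F_\xi(z)$ is parallel to $z$ at some $z\in\partial N$. The component of $\xi$ orthogonal to $z$ is then $\nabla v(z)$, whose length is at most $|\xi|/100$. It follows that $|\xi\cdot z|\ge99|\xi|$, and so

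$$|F_\xi(z)|\ge98|\xi|-6s\ge43s.$$

Hence $F_\xi-c$ is regular at every point of $N$ whenever $|c|\le24s$. Lemma 7.1, with $\ell\equiv1$, gives

$$H(F_\xi;c,c')=0\qquad\text{for }-24s\le c\le c'\le24s.$$

By (3.4) and (3.5), the interval $[b,b'+(n+1)\eta]$ lies in $[-24s,24s]$. Moreover $|F_\lambda-F_\xi|\le101\rho=\eta/2$ on $N$. By (H3), the maps

$$\tau_\eta:H\big(F_\lambda;b+(i+1)\eta,b'+(i+1)\eta\big)\to H(F_\lambda;b+i\eta,b'+i\eta),\qquad i=0,\dots,n,$$

factor through trivial groups, so they vanish.

*4: Conclusion.* Step 3 and Lemma 7.2 contradict (3.6). Therefore $\Delta<202(n+2)\rho$, and (3.3) gives the statement. ∎

**Proof of Corollary 2.4.** For $|\xi|>L$ we have $\deg(\nabla u,B_R,\xi)=0$. If such a $\xi$ is a regular value and has a preimage, it therefore has preimages with both signs of the Jacobian. By Sard's theorem and the area formula,

$$\big|\nabla u(\overline B_R)\setminus\overline B_L\big|\le\int_{B_R}(\det D^2u)^\pm.$$

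Theorem 2.3 thus applies to every $\rho$ for which $|B_\rho|$ exceeds this integral. ∎

## 4. Continuity of the gradient at the critical exponent

We select a sequence of concentric spheres at whose points $u$ has a first order expansion with a Hölder remainder. Corollary 2.4 then compares the maxima of the gradient on two consecutive spheres, with a summable error.

**Proof of Theorem 2.1.** We take $x=0$. After subtracting a linear function, which does not change $D^2u$, we can assume $(\nabla u)_B=0$. Set

$$\varepsilon=\|D^2u\|_{L^n(B)},\qquad\alpha=1-\tfrac1q,\qquad G=R^\alpha\|g\|_{L^q(B)}^{1/n}.$$

The constants $C$ depend only on $n$ and $q$.

*1: Choice of the spheres.* Let $E(t)=\int_{\partial B_t}|D^2u|^n\,d\mathcal H^{n-1}$ for $0<t<2R$, and $E=0$ elsewhere. Then $\int E=\varepsilon^n$. By the weak type inequality for the maximal function, for each $k\ge0$ there is a radius $r_k\in(4^{-k}R/2,\,4^{-k}R)$ such that

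$$\int_{r_k-t}^{r_k+t}E\le C\varepsilon^n\frac t{r_k}\qquad\text{for all }t>0.$$

Consequently

$$\|D^2u\|_{L^n(B_t(z))}\le C\varepsilon(t/r_k)^{1/n}\qquad\text{for }|z|=r_k,\ 0<t\le r_k. \tag{4.1}$$

Let $u_t$ be the standard mollification of $u$ at scale $t$. By the Poincaré inequality, the mean $(\nabla u)_{B_t(z)}$ differs from $\nabla u_t(z)$ by at most $C\|D^2u\|_{L^n(B_t(z))}$. The same bound holds for its difference from $(\nabla u)_{B_{t'}(z)}$ when $t/2\le t'\le t$. Summing a geometric series, we find that for $|z|=r_k$ the means converge to a vector $P(z)$, and

$$|(\nabla u)_{B_t(z)}-P(z)|+|\nabla u_t(z)-P(z)|\le C\varepsilon(t/r_k)^{1/n}\qquad\text{for }0<t\le r_k. \tag{4.2}$$

The Sobolev and Morrey inequalities give, for $|y-z|\le t$,

$$|u(y)-u(z)-(\nabla u)_{B_t(z)}\cdot(y-z)|\le Ct\|D^2u\|_{L^n(B_t(z))}.$$

Together with (4.1) and (4.2) this yields

$$|u(y)-u(z)-P(z)\cdot(y-z)|\le C\varepsilon\,t\,(t/r_k)^{1/n}\qquad\text{if }|z|=r_k,\ |y-z|=t\le r_k. \tag{4.3}$$

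Set $L_k=\sup_{|z|=r_k}|P(z)|$. From (4.2) with $t=r_0$ and the Poincaré inequality on $B$ we obtain $L_0\le C\varepsilon$.

*2: The inequality on each ball.* Apply Corollary 2.4 to $u_t$ on $\overline B_{r_k}$ and let $t\downarrow0$. By (4.2), the maximum of $|\nabla u_t|$ on $\partial B_{r_k}$ tends to $L_k$. Since $D^2u_t\to D^2u$ in $L^n(B_{r_k})$, the determinants converge in $L^1(B_{r_k})$. By Hölder's inequality, $(\int_{B_{r_k}}g)^{1/n}\le CG4^{-k\alpha}$. Hence

$$|u(y)-u(z)|\le L_k|y-z|+CG\,4^{-k\alpha}r_k\qquad\text{for }y,z\in\overline B_{r_k}. \tag{4.4}$$

*3: Comparison of consecutive spheres.* Notice that $2r_{k+1}\le r_k\le8r_{k+1}$. Let $|z|=r_{k+1}$ with $P(z)\ne0$, and let $0<h\le1$. The point

$$y=z+hr_{k+1}\frac{P(z)}{|P(z)|}$$

lies in $\overline B_{r_k}$. Combining (4.3) with (4.4) and dividing by $hr_{k+1}$, we find

$$|P(z)|\le L_k+C\varepsilon h^{1/n}+CG\,4^{-k\alpha}h^{-1}.$$

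The choice $h=2^{-k\alpha}$ gives

$$L_{k+1}\le L_k+C\varepsilon\,2^{-k\alpha/n}+CG\,2^{-k\alpha}.$$

Therefore $\sup_kL_k\le C(\varepsilon+G)$.

*4: Conclusion.* Suppose that $u$ is differentiable at $0$. Take $z=0$ and $|y|=r_k$ in (4.4), divide by $r_k$, and let $k\to\infty$. We obtain $|\nabla u(0)|\le\sup_kL_k$.

This proves (2.1) at every point of differentiability, hence almost everywhere. The mean $(\nabla u)_{B_{2R}(x)}$ is continuous in $x$, and the right-hand side of (2.1) tends to zero locally uniformly as $R\downarrow0$. Thus $\nabla u$ agrees a.e. with a continuous function. So $u\in C^1(\Omega)$, and (2.1) holds everywhere. ∎

## 5. Contact sets when the gradient range is negligible

**Proof of Theorem 2.6 (1).** We can assume that $x=0$, $u(0)=0$ and $\nabla u(0)=0$. Write $Z=Z_0$ and suppose that $0\notin\operatorname{conv}(Z\cap\partial D)$. There is then an affine function $\ell$ with $\ell(0)>0$ and $\ell<0$ on $Z\cap\partial D$. The set

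$$K=Z\cap\overline D\cap\{\ell\ge0\}$$

is a compact subset of $D$ containing $0$.

*1: Localization.* Choose a smooth function $\psi_0$ which is less than $-1$ on $K$, is greater than $1$ outside a compact subset of $D$, and has $0$ as a regular value. On the compact set

$$S=\{|\psi_0|\le1,\ \ell\ge0,\ u=0\}$$

we have $\nabla u\neq0$. Lemma 7.3 gives a small perturbation $\psi$ of $\psi_0$ such that $N=\{\psi\le0\}$ is a $C^1$ body, $K\subset N\subset D$, and $u$ is regular at each point of $\partial N\cap\{\ell\ge0\}$.

By compactness there is $\sigma>0$ with the following property. Whenever $|\lambda|\le2\sigma$ and $|s|,|c|\le\sigma$, the vector $\lambda+s\nabla\ell$ belongs to $U$, and the function

$$F_\lambda-s\ell-c,\qquad\text{where }F_\lambda(z)=u(z)-\lambda\cdot z,$$

is regular at each point of $\partial N\cap\{\ell\ge0\}$. In the rest of the proof all sublevel sets are taken in $N^+=N\cap\{\ell\ge0\}$, and $M=\max_{N^+}\ell$.

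*2: Tilting across a negligible set of slopes.* Consider the compact sets

$$S_\lambda=\{s\in[-\sigma,0]:\ \lambda+s\nabla\ell\in\nabla u(N)\}.$$

By Fubini's theorem, $S_\lambda$ is negligible for a.e. $\lambda\in B_{2\sigma}$. Fix such a $\lambda$. We say that an interval $[s,s']\subset[-\sigma,0]$ *has order* $\eta$ if the shift map

$$H(F_\lambda;s\ell+c',s'\ell+c')\to H(F_\lambda;s\ell+c,s'\ell+c)$$

vanishes whenever $0\le c\le c'\le\sigma$ and $c'-c\ge\eta$. We observe three facts.

- An interval disjoint from $S_\lambda$ has order $0$. Indeed, the groups vanish by Step 1 and Lemma 7.1.
- Every interval has order $M(s'-s)$. Indeed, if $c'-c\ge M(s'-s)$ then $\{F_\lambda\le s'\ell+c\}\subset\{F_\lambda\le s\ell+c'\}$, so the map factors through the cohomology of a pair of equal sets.
- If $[s,s']$ and $[s',s'']$ have orders $\eta_1$ and $\eta_2$, then $[s,s'']$ has order $\eta_1+\eta_2$. Indeed, by (H1) a class for $[s,s'']$, once shifted by $\eta_1$, comes from a class for $[s',s'']$. The remaining shift annihilates the latter.

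We can divide $[-\sigma,0]$ into finitely many intervals so that those meeting $S_\lambda$ have arbitrarily small total length. Hence $[-\sigma,0]$ has order $\eta$ for every $\eta>0$.

Now let $\lambda\in B_\sigma$ be arbitrary and let $0<\eta\le\sigma$. Choose $\lambda'\in B_{2\sigma}$ with $S_{\lambda'}$ negligible and $|F_\lambda-F_{\lambda'}|\le\eta/3$ on $N^+$. By (H3), the map $\tau_\eta$ with target $H(F_\lambda;-\sigma\ell,0)$ vanishes. From (H2) we conclude that

$$H(F_\lambda;-\sigma\ell,0)=0\qquad\text{for every }\lambda\in B_\sigma.$$

*3: Conclusion.* Lemma 7.2, with $\eta=0$ and $\Lambda=B_\sigma$, gives

$$H(\varphi;-\sigma\ell,0)=0,\qquad\text{where }\varphi(z)=u(z)+\sigma|z|.$$

Since $u(z)=o(|z|)$, the origin is an isolated point of $\{\varphi\le0\}$. Since $\ell(0)>0$, it does not belong to $\{\varphi\le-\sigma\ell\}$. Its indicator function is therefore a nonzero class of degree zero, a contradiction. ∎

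**Proof of Theorem 2.6 (2).** Let $p=\nabla u(x)$. For a $(k+1)$-dimensional subspace $W$, let $\pi_W$ be the orthogonal projection on $W$. For $\xi\ne0$, the invariant measure of $\{W:|\pi_W\xi|\le r\}$ is at most $C(r/|\xi|)^{k+1}$ [Ma, Lemma 3.11]. Since $\mathcal H^{k+1}(\nabla u(\Omega))=0$, covering by balls the parts of $\nabla u(\Omega)$ at distance at least $1/j$ from $p$ shows that

$$\nabla u(\Omega)\cap(p+W^\perp)=\{p\}\qquad\text{for a.e. }W.$$

For such a $W$, the restriction of $u$ to $\Pi=x+W$ has contact set $Z_x\cap\Pi$ at $x$. Its gradient range lies in $\pi_W(\nabla u(\Omega))$, which is negligible in $W$. Part (1) gives the claim for these planes.

Any other plane through $x$ is a limit of such planes. The claim passes to the limit by Carathéodory's theorem, because $Z_x\cap\partial D$ is compact. ∎

**Proof of Theorem 2.6 (3).** Take $x=0$, write $Z=Z_0$, and let $V$ be the subspace in the statement. Choose balls $Y\subset V$ and $X\subset V^\perp$ centered at $0$ such that $\overline Y\times\overline X\subset\Omega$, the projection of $Z\cap(\overline Y\times\overline X)$ to $V^\perp$ is injective, and $Z$ does not meet $\partial Y\times\overline X$.

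Let $z=(y,w)\in Z\cap(Y\times X)$, and let $w_0,w_1\in X$ be such that $w$ lies in the open segment between them. Let $X'$ be the intersection of $X$ with the open slab bounded by the hyperplanes through $w_0$ and $w_1$ orthogonal to this segment. Since $Z_z=Z$, we can apply (2) at $z$, with the open set $Y\times X'$ and with the product of $V$ and the line through $w_0,w_1$. It shows that $Z\cap(Y\times X)$ has a point over $w_0$ and a point over $w_1$, and that $z$ lies on the segment joining them.

Taking $z=0$ and $w_0=-w_1$, we see that $Z\cap(Y\times X)$ is the graph of a map defined on all of $X$. Taking general $z$, we see that this map is affine on every segment, hence affine. ∎

**5.1. Remark.** The graph of a continuous function is negligible. Part (1) therefore applies to every $C^1$ solution of $\partial_tu+h(\nabla_xu)=0$, in any dimension, with a merely continuous Hamiltonian $h$.

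**Proof of Theorem 2.2.** Theorem 2.1 applies with $g=0$. Thus $u\in C^1$, and (2.1) together with the Poincaré inequality gives

$$\big(\operatorname{diam}\nabla u(B_R(x))\big)^n\le C\int_{B_{3R}(x)}|D^2u|^n\qquad\text{if }B_{3R}(x)\Subset\Omega.$$

As in [MM], cover an open set $O\Subset\Omega$ by balls whose triples lie in $O$ and have bounded overlap. We get $|\nabla u(O)|\le C\int_O|D^2u|^n$. So $\nabla u$ maps negligible sets to negligible sets, and the area formula holds for it.

Let $p\in\nabla u(D)\setminus\nabla u(\partial D)$, and let $U$ be an open ball centered at $p$ which does not meet $\nabla u(\partial D)$. The area formula, the sign assumption and the integral formula for the degree [FG, Chapter 5] give

$$|\nabla u(D)\cap U|\le\Big|\int_{D\cap\{\nabla u\in U\}}\det D^2u\Big|=|\deg(\nabla u,D,p)|\,|U|.$$

Choose an open set $D'\Subset D$ containing the nonempty compact set $D\cap\{\nabla u=p\}$. If the degree were zero, Theorem 2.6 (1), applied in $D$, would give a point of $\partial D'$ where $\nabla u=p$. This is impossible.

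The degree is thus nonzero, and $p$ is interior to $\nabla u(D)$. This proves (1.2). In the last case of the statement, each $p\in\nabla u(\Omega)\setminus\nabla u(\partial\Omega)$ has compact preimage in $\Omega$, so it is interior to $\nabla u(\Omega)$. The boundary of the compact set $\nabla u(\overline\Omega)$ then lies in $\nabla u(\partial\Omega)$. A compact set is contained in the convex hull of its boundary, and the proof is complete. ∎

## 6. Failure of continuity under weaker assumptions

The following standard examples, all defined near the origin, show that the assumptions of Theorem 2.1 are sharp in the scale of Lebesgue and Sobolev spaces.

**6.1. Example** ($q=1$). Let $u(x)=x_1\log\log(1/|x|)$. Then

$$|D^2u|\le\frac C{|x|\log(1/|x|)},$$

so $u\in W^{2,n}$ and $\det D^2u\in L^1$. The gradient is unbounded.

**6.2. Example** (Sobolev exponent $p<n$). Let $u(x)=|x|^a$, with $0<a<1$. Then

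$$\det D^2u=a^n(a-1)|x|^{n(a-2)}<0,$$

so $(\det D^2u)^+=0$. We have $u\in W^{2,p}$ when $(2-a)p<n$, which holds for $a$ close to $1$. The gradient is unbounded, so the maximum principle fails as well.

**6.3. Example** (fields which are not gradients). The field $(\log\log(1/|x|),0,\dots,0)$ belongs to $W^{1,n}$, has zero Jacobian and is unbounded.

## 7. Auxiliary lemmas

The first lemma is the deformation lemma of Morse theory, for a pencil of level sets.

**7.1. Lemma.** *Let $N=\{\psi\le0\}$ be a $C^1$ body and let $F$ be of class $C^1$ near $N$. Let $\ell$ be affine, possibly constant, and put $N^+=N\cap\{\ell\ge0\}$. If $F-s\ell$ is regular at every point of $N^+$ for every $s\in[0,\sigma]$, then $H(F;0,\sigma\ell)=0$ on $N^+$.*

**Proof.** At each point of the compact set

$$\Gamma=\{(z,s)\in N^+\times[0,\sigma]:\ F(z)=s\ell(z)\}$$

there is a vector $Y$ such that

$$(\nabla F(z)-s\nabla\ell)\cdot Y<-1,\qquad\text{and}\qquad\nabla\psi(z)\cdot Y<0\ \text{ if }z\in\partial N.$$

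These conditions are convex in $Y$ and persist at nearby points. A partition of unity gives a smooth compactly supported field $Y(z,s)$ which satisfies them on $\Gamma$.

Where $\ell>0$, set $h=F/\ell$ and consider the equation

$$\dot z=\ell(z)\,Y(z,h(z)),$$

whose right-hand side is locally Lipschitz. As long as a solution lies in $N\cap\{0\le h\le\sigma\}$, we have

$$\dot h=(\nabla F-h\nabla\ell)\cdot Y<-1,\qquad\Big|\frac d{dt}\log\ell\Big|\le C,\qquad\dot\psi<0\ \text{ on }\partial N.$$

So the solution starting at a point $z\in N^+$ with $0<F(z)\le\sigma\ell(z)$ stays in $N\cap\{\ell>0\}$ until it reaches $\{F=0\}$. This happens at a time $T(z)\le h(z)$, which is continuous in $z$ because $\dot h<-1$. The length of the path is at most $C\ell(z)h(z)=CF(z)$.

Move each such point along its path for the time $\theta T(z)$, with $0\le\theta\le1$, and keep $\{F\le0\}$ fixed. The bound on the length shows that this homotopy is continuous also at the points of $\{F\le0\}$. It is a deformation retraction of $\{F\le\sigma\ell\}$ onto $\{F\le0\}$. ∎

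The second lemma passes from linear perturbations to convex ones. We use two facts on a continuous map $\pi:X\to X'$ of locally compact Hausdorff spaces and a sheaf $\mathcal F$ on $X$, see [KS, §§2.5–2.6].

- The stalk of $R^j\pi_!\mathcal F$ at a point is $H^j_c$ of the fiber, with coefficients in $\mathcal F$.
- There is a spectral sequence $H^p_c(X';R^j\pi_!\mathcal F)\Rightarrow H_c^{p+j}(X;\mathcal F)$, natural in $\mathcal F$.

**7.2. Lemma.** *Let $N\subset\mathbb R^n$ be compact, let $v$ and $b\le b'$ be continuous on $N$, and let $x_*\in\mathbb R^n$ and $\eta\ge0$. Let $\Lambda\subset\mathbb R^n$ be nonempty, bounded, open and convex. Set*

$$F_\lambda(z)=v(z)-\lambda\cdot(z-x_*),\qquad\varphi=\sup_{\lambda\in\Lambda}F_\lambda,\qquad b_i=b+i\eta,\qquad b_i'=b'+i\eta.$$

*Suppose that $\tau_\eta:H(F_\lambda;b_{i+1},b_{i+1}')\to H(F_\lambda;b_i,b_i')$ vanishes for all $\lambda\in\Lambda$ and $i=0,\dots,n$. Then $\tau_{(n+1)\eta}:H(\varphi;b_{n+1},b_{n+1}')\to H(\varphi;b,b')$ vanishes.*

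**Proof.** For an open set $O$, let $\Bbbk_O$ be the constant sheaf on $O$ extended by zero. For any continuous $F$, the group $H(F;b,b')$ is the cohomology of $N$ with coefficients in $\Bbbk_{\{F>b\}}/\Bbbk_{\{F>b'\}}$. The shift maps are induced by the inclusions of the open sets.

For a continuous function $c$ on $N$ let

$$O(c)=\{(z,\lambda)\in N\times\Lambda:\ F_\lambda(z)>c(z)\}.$$

Consider the sheaves $\mathcal F_i=\Bbbk_{O(b_i)}/\Bbbk_{O(b_i')}$ and the natural morphisms $\mathcal F_{i+1}\to\mathcal F_i$. We compute the induced maps on $H_c^*(N\times\Lambda;\cdot)$ in two ways.

*1: The projection $\pi$ on $N$.* The fiber of $O(c)$ over $z$ is an open convex subset of $\Lambda$, which is nonempty exactly when $\varphi(z)>c(z)$. In that case its compactly supported cohomology is $\Bbbk$, in degree $n$, and it maps isomorphically onto that of $\Lambda$.

Hence $R^j\pi_!\Bbbk_{O(c)}=0$ for $j\ne n$. Moreover, the morphism to $R^n\pi_!\Bbbk_{N\times\Lambda}=\Bbbk_N$ identifies $R^n\pi_!\Bbbk_{O(c)}$ with the subsheaf $\Bbbk_{\{\varphi>c\}}$. By the long exact sequence,

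$$R^n\pi_!\mathcal F_i=\Bbbk_{\{\varphi>b_i\}}/\Bbbk_{\{\varphi>b_i'\}},$$

and the other direct images vanish. Therefore

$$H_c^{j+n}(N\times\Lambda;\mathcal F_i)=H^j(\varphi;b_i,b_i'),$$

and $\mathcal F_{i+1}\to\mathcal F_i$ induces the map $\tau_\eta$ of $\varphi$.

*2: The projection $\varpi$ on $\Lambda$.* The stalk of $R^j\varpi_!\mathcal F_i$ at $\lambda$ is $H^j(F_\lambda;b_i,b_i')$. By assumption the morphisms $R^j\varpi_!\mathcal F_{i+1}\to R^j\varpi_!\mathcal F_i$ vanish on all stalks, so they vanish.

The induced map of spectral sequences is then zero from the second page on. So the map $H_c^*(N\times\Lambda;\mathcal F_{i+1})\to H_c^*(N\times\Lambda;\mathcal F_i)$ raises the filtration index $p$ by at least one. Since $H^p_c(\Lambda;\cdot)=0$ for $p>n$, the composition of $n+1$ such maps is zero. ∎

The last lemma replaces Sard's theorem, which is not available for $C^1$ functions.

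**7.3. Lemma.** *Let $F$ be of class $C^1$ near a compact set $S$, with $F=0$ and $\nabla F\ne0$ on $S$. Every $\psi_0\in C^1(\mathbb R^n)$ has a perturbation $\psi$, arbitrarily small in $C^1$, such that $\nabla F$ and $\nabla\psi$ are linearly independent on $S\cap\{\psi=0\}$.*

**Proof.** On each compact subset of $S$ the required property is open in $\psi$. By a finite covering, it is enough to obtain it on a compact piece $S'$ near which $\{F=0\}$ is a $C^1$ graph $z_n=\zeta(z')$, in suitable coordinates.

Let $\beta_0(z')=\psi_0(z',\zeta(z'))$. Approximate $\beta_0$ in $C^1$ by a smooth function $\beta$. By Sard's theorem we can add a small constant so that $0$ is a regular value of $\beta$. Take a cutoff function $\chi$, supported in the chart and equal to $1$ near $S'$, and set

$$\psi(z)=\psi_0(z)+\chi(z)\big(\beta(z')-\beta_0(z')\big).$$

Near $S'$ the restriction of $\psi$ to the graph is $\beta$, so its tangential gradient does not vanish at its zeros. ∎

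## 8. A remark on isometric immersions

Theorem 2.1 asks for very little on the determinant, and this allows one to absorb the lower order terms produced by a curved metric.

**8.1. Theorem.** *Let $\gamma$ be a Riemannian metric of class $C^{1,1}$ on $\Omega\subset\mathbb R^n$, and let $1\le k\le n-1$. If $\Phi\in W^{2,n}_{\rm loc}(\Omega;\mathbb R^{n+k})$ satisfies $\partial_i\Phi\cdot\partial_j\Phi=\gamma_{ij}$ a.e., then $\Phi\in C^1$.*

**Proof.** The first step is the computation of [JP, §2], with a nonconstant metric.

*1: The Gauss equation.* The identities

$$2\,\partial_{ij}\Phi\cdot\partial_l\Phi=\partial_i\gamma_{jl}+\partial_j\gamma_{il}-\partial_l\gamma_{ij},$$

$$2\big(\partial_{im}\Phi\cdot\partial_{jl}\Phi-\partial_{ij}\Phi\cdot\partial_{lm}\Phi\big)=\partial_{lm}\gamma_{ij}+\partial_{ij}\gamma_{lm}-\partial_{jl}\gamma_{im}-\partial_{im}\gamma_{jl}$$

hold for a smooth map and its induced metric. By approximation in $W^{2,2}_{\rm loc}$ they hold for $\Phi$ and $\gamma$.

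By the first identity, the tangential part of $D^2\Phi$ is locally bounded. At a.e. point we regard the normal part $A=(A_{ij})$ as a symmetric bilinear form with values in $\mathbb R^k$. By the second identity,

$$\mathcal R(A)=\big(A_{ij}\cdot A_{lm}-A_{im}\cdot A_{jl}\big)_{i,j,l,m}$$

is locally bounded too.

*2: An algebraic inequality.* A lemma of É. Cartan, recalled in [JP, §2], states that if $\mathcal R(A)=0$ then $A$ has a kernel of dimension at least $n-k\ge1$. In that case $\det(\nu\cdot A)=0$ for every $\nu\in\mathbb R^k$.

The Łojasiewicz inequality [BCR, §2.6] states the following. If $a_1,a_2$ are continuous semialgebraic functions on a compact semialgebraic set, and $a_1$ vanishes wherever $a_2$ does, then $|a_1|\le C|a_2|^\theta$ for some $\theta>0$. We apply it on $\{|A|=1,\ |\nu|\le1\}$, and we can take $\theta\le1/2$. By homogeneity,

$$|\det(\nu\cdot A)|\le C|A|^{n-2\theta}|\mathcal R(A)|^\theta\qquad\text{for all }A\text{ and }|\nu|\le1.$$

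*3: Conclusion.* The Hessian of a component $u$ of $\Phi$ is the sum of a locally bounded matrix and of $\nu\cdot A$, where $\nu$ is the normal projection of the corresponding coordinate vector. Hence, locally,

$$|\det D^2u|\le C\big(1+|D^2\Phi|\big)^{n-2\theta}.$$

The right-hand side belongs to $L^q_{\rm loc}$ with $q=n/(n-2\theta)>1$, and Theorem 2.1 applies. ∎

The table summarizes when a vector field is necessarily continuous, depending on its class and on its Jacobian $J$.

| | $J$ does not change sign | $J^+$ or $J^-$ in $L^q$, $q>1$ | no condition on $J$ |
|---|---|---|---|
| gradients in $W^{1,n}$ | ✓, with (1.2) (§5) | ✓ (§4) | ✗ (Ex. 6.1) |
| gradients in $W^{1,p}$, $p<n$ | ✗ (Ex. 6.2) | ✗ | ✗ |
| general fields in $W^{1,n}$ | ✗ (Ex. 6.3) | ✗ | ✗ |

## Nomenclature

- $(\nabla u)_B$: mean of $\nabla u$ on the ball $B$.
- $t^\pm$: positive and negative parts, $\max\{\pm t,0\}$.
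- $\operatorname{conv}$: convex hull.
- $\deg$: Brouwer degree.
- $Z_x$: contact set, see Definition 2.5.
- $H(F;b,b')$, $\tau_\eta$: cohomology of a pair of sublevel sets and shift map, see §2.
- $C^1$ body, regular function: see Definition 2.7.
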